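\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}
\def\CP{\mathbb{CP}}\def\Oc{\mathcal O}\def\Cc{\mathcal C}
\def\dg{\mathsf d}\def\bt{\mathbf t}\def\hb{\hbar}
\def\tq{\tilde q}\def\tQ{\tilde Q}\def\ttau{\tilde\tau}
\def\tm{\tilde m}\def\ts{\tilde s}\def\tz{\tilde\zeta}
\def\cl{\langle X\rangle}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}

\title[Modularity of quantum $K$-theory]{Modularity of quantum $K$-theory\\ and the Gamma class}
\author{Claude}
\date{Autonomous unpublished manuscript}
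\keywords{Quantum $K$-theory, $q$-difference equations, quantum differential equations, Gamma class, quantum modular forms}
\subjclass[2020]{14N35, 53D45, 39A13, 11F37}

\begin{abstract}
We consider the $q$-difference equation of the quantum $K$-theory of a smooth projective variety and compare its fundamental solution at $q=e^{2\pi i\tau}$ with the solution at a modular transform of $\tau$. We insert between the two a characteristic class built from Faddeev's quantum dilogarithm. We prove that the poles of the quotient cancel at all rational points of a half-line, and that this property determines the class.

If the difference equation converges, as it does for every flag variety $G/P$, the quotient continues holomorphically across the half-line. Thus the fundamental solution is a holomorphic quantum modular form.

For a Fano variety, the limit $\tau\to0$ turns one solution into quantum cohomology and the other into ordinary $K$-theory. The quotient becomes the labeling of solutions of the quantum differential equations by $K$-theory through the Gamma class.
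\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Solutions of the quantum differential equations of a smooth projective variety $X$ are expected to be labeled by the $K$-theory of $X$. The labeling proposed in \cite{Ir,KKP} assigns to a class $E$ the solution whose leading term is the Chern character of $E$ times the Gamma class of $X$. It underlies the Gamma conjectures of \cite{GGI}.

For partial flag varieties, V.~Tarasov and A.~Varchenko \cite{TV} found this labeling in a hypergeometric Landau--Ginzburg mirror. Their integrand is a product of Gamma functions, and a $K$-theory class enters as a periodic factor. There, as in \cite{CV,Ch}, the Gamma class is extracted from a mirror or from explicit solutions. A general $X$ has neither, and one may ask what in the theory of rational curves produces the Gamma function and the lattice $K(X)$.

In this paper we give an answer that uses no mirror. Quantum $K$-theory has a modular symmetry, and the labeling is a boundary value of that symmetry.

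Let us look first at $X=\CP^n$. Its $K$-theory is generated by the class $P=e^y$ of $\Oc(-1)$, where $y^{n+1}=0$. By \cite{GL}, its $K$-theoretic $J$-function divided by $1-q$ is
\begin{equation}\label{I}
I(Q,q;P)=\sum_{k\ge0}\frac{Q^k}{\prod_{l=1}^k(1-Pq^l)^{n+1}}\,.
\end{equation}
The coefficients have poles at all roots of unity. Put $q=e^{2\pi i\tau}$, $\tq=e^{-2\pi i/\tau}$, and for $\Im\tau>0$,
\[
G(y,\tau)=\prod_{k\ge1}\frac{1-e^{y/\tau}\tq^{\,k}}{1-e^yq^k}\,,\qquad
\Phi(y)=e^{-ty/2\pi i\tau}\Bigl(\frac{G(y,\tau)}{1-e^y}\Bigr)^{n+1}.
\]
The function $G$ is essentially Faddeev's quantum dilogarithm. It is meromorphic for all $\tau\notin\R_{\le0}$. Its functional equations give
\[
\sum_{k,l\ge0}\Res_{y=-2\pi i(k\tau+l)}\Phi(y)=
\Res_{y=0}\,\Phi(y)\,I(e^t,q^{-1};e^y)\,I(e^{t/\tau},\tq\,;e^{y/\tau})\,.
\]
The left-hand side is a contour integral, and it stays regular when the poles of $\Phi$ collide at a positive rational $\tau$. Hence the singularities of the two series on the right cancel. If $y=2\pi i\tau x$ and $\tau\to0$, then after a rescaling $\Phi$ becomes the master function $p^{-x}\,\Gamma(x)^{n+1}$ of \cite{TV}. The class $P$ of the second series becomes $e^{2\pi ix}$, the periodic function through which $K$-theory enters in \cite{TV}.

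We show that this cancellation holds for every $X$. Let $S(Q,q)$ be the fundamental solution of the quantum $K$-theory of $X$. Fix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$ with $c>0$, and put
\[
j=c\tau+d\,,\qquad \ttau=(a\tau+b)/j\,,\qquad q=e^{2\pi i\tau},\qquad\tq=e^{2\pi i\ttau}.
\]
In Section \ref{sec:Z} we define a multiplicative characteristic class $\Gamma_\gamma(\tau)$, the \emph{modular Gamma class}. For $t\in H^2(X;\C)$, set
\begin{equation}\label{Z}
Z_\gamma(t,\tau)=S(e^t,q)^{-1}\;\Gamma_\gamma(\tau)\,e^{\,ct/2\pi ij}\,j^{-\dg}\;S(e^{t/j},\tq)\,,
\end{equation}
where $\dg$ acts on $H^{2k}(X)$ as $k$. This is a sum of terms $Z_{\beta,\beta'}$ indexed by pairs of curve classes, one from each factor $S$.

\begin{thm}\label{th1}
Let $X$ be a smooth projective variety, $r$ a rational number with $cr+d>0$, and $\nu\in H_2(X;\Q)$. Then the finite sum of the terms $Z_{\beta,\beta'}$ with $\beta+\beta'/(cr+d)=\nu$ is holomorphic at $\tau=r$. Up to a scalar function of $\tau$, the class $\Gamma_\gamma$ is the only multiplicative class for which this holds for all $X$.
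\end{thm}

This is proved in Theorem \ref{cancel} and Proposition \ref{unique}.

\begin{thm}\label{th2}
Assume that the difference equation of $X$ converges, see Definition \ref{conv}. Then, for $t$ close to the large radius limit, $Z_\gamma$ continues holomorphically across each point of the half-line $c\tau+d>0$. If $X$ is a flag variety $G/P$, then $Z_\gamma$ is meromorphic for all $t$ and all $\tau$ with $c\tau+d\notin\R_{\le0}$.
\end{thm}

See Theorem \ref{analytic} and Corollary \ref{flag}. The matrices $Z_\gamma$ form a cocycle, so Theorem \ref{th2} says that $S$ is a holomorphic quantum modular form in the sense of D.~Zagier, see \cite{GZ,GW}.

\begin{thm}\label{th3}
Let $X$ be a Fano variety with a convergent difference equation, let $\sigma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and let $E\in K(X)$. After a rescaling, $Z_\sigma E$ tends as $\tau\to0$ to the solution of the quantum differential equations with leading term $\widehat\Gamma_X\,(-2\pi i)^{\dg}\ch(E)$.
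\end{thm}

The exact statement is Theorem \ref{limit}. So the lattice that labels the solutions is a second copy of quantum $K$-theory, taken at its classical point. The Gamma class is what remains of the unique class that makes the poles cancel.

Continuation across the real axis was known for $q$-hypergeometric series, where it comes from integrals of Faddeev's function \cite{Fa}. It appears in the $q$-Toda chain \cite{KLS}, in three-dimensional gauge theory \cite{BDP}, and in quantum topology \cite{GK,GZ,GW}. The form of \eqref{Z} is modeled on those works.

Our geometric input is the adelic characterization of A.~Givental and V.~Tonita \cite{GT}, which describes $S$ near each root of unity separately. The new step is to compare two different roots of unity. Their descriptions differ by a rescaling, and the quantum differential equations absorb it. A different cancellation of poles, between $q$ and $q^{p^2}$, was found for quiver varieties in \cite{KS}. The limit $q\to1$ of the $J$-function alone is treated in \cite{MR}, and our estimates for that limit follow the pattern of \cite{Sa}.

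The results have two limitations. We do not prove that the labeling is compatible with the Stokes structure, so the Gamma conjectures are not settled here. We also do not prove that the difference equation always converges. Theorem \ref{th1} is unconditional, and Theorems \ref{th2} and \ref{th3} are unconditional for all $G/P$, in particular for the varieties of \cite{TV}.

Sections \ref{sec:eq} and \ref{sec:Z} introduce the equations and the cocycle. Section \ref{sec:roots} describes $S$ near roots of unity. The three theorems are proved in Sections \ref{sec:poles}, \ref{sec:an} and \ref{sec:lim}. Two auxiliary lemmas are proved in the appendices.

\section{Difference and differential equations}\label{sec:eq}

\subsection{Notations}
Let $X$ be a connected smooth complex projective variety of dimension $n$, and let $H=H^{\rm even}(X;\C)$. We identify $K^0(X)\otimes\C$ with $H$ by the Chern character. The Adams operation $\Psi^m$ is then $m^{\dg}$. Let $y_1,\dots,y_n$ be the Chern roots of the cotangent bundle, so that $c_1=-\sum_iy_i$. For a series $g(y)$, write $g\cl=\prod_ig(y_i)$.

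The letter $\beta$ denotes an effective curve class modulo torsion. Fix an ample line bundle with first Chern class $\omega$. Put $|\beta|=(\omega,\beta)$, and let $P$ be multiplication by $e^{-\omega}$. The number of classes with $|\beta|=k$ grows at most polynomially in $k$.

For $w\in H^2(X;\C)$, we write $Q^m$, $Qe^w$, $e^w$ for the substitutions that replace the Novikov monomial $Q^\beta$ by $Q^{m\beta}$, $Q^\beta e^{(w,\beta)}$, $e^{(w,\beta)}$, respectively.

\subsection{Difference equation}
Define $S(Q,q)=\sum_\beta Q^\beta S_\beta(q)$ by $S_0=1$ and
\[
\chi\bigl(X;(S_\beta(q)u)\otimes v\bigr)=
\chi\Bigl(\overline M_{0,2}(X,\beta);\ \Oc^{\rm vir}\otimes\frac{\ev_1^*u\otimes\ev_2^*v}{1-qL}\Bigr),\qquad\beta\ne0\,.
\]
Here $\Oc^{\rm vir}$ is the virtual structure sheaf of \cite{Le}, and $L$ is the cotangent line at the second marked point. Each $S_\beta(q)$ is a rational function whose poles are roots of unity. The vector $Su$ is the derivative of the big $J$-function at the zero input in the direction $u$. For $\CP^n$ the vector $S1$ is the series \eqref{I}.

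\begin{thm}[{\cite[Section 9]{GT}, \cite{IMT}}]\label{thmA}
Define $A=\sum_\beta Q^\beta A_\beta(q)$ by
\begin{equation}\label{diff}
P\,S(Qq^\omega,q)=S(Q,q)\,A(Q,q)\,.
\end{equation}
Then $A_0=P$, and each $A_\beta(q)$ is a Laurent polynomial in $q$.
\end{thm}

\begin{defn}\label{conv}
The difference equation \emph{converges} if for each compact subset of $\C^\times$ there is $C$ such that $\|A_\beta(q)\|\le C^{|\beta|}$ on that subset for all $\beta\ne0$.
\end{defn}

For $X=G/P$, the series $A$ is a polynomial in $Q$ by \cite{ACT}, so the equation converges.

\subsection{Quantum differential equations}
For $\bt\in H$, define $M(\bt,Q;z)$ by
\[
\int_X(Mu)\,v=\int_Xu\,v+\sum_{(\beta,k)\ne(0,0)}\frac{Q^\beta}{k!}
\Bigl\langle u,\bt,\dots,\bt,\frac v{-z-\psi}\Bigr\rangle_{0,k+2,\beta}\,.
\]
Let $*_\bt$ be the big quantum product. We use the differential equation, the divisor equation and homogeneity:
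\begin{align}
-z\,\partial_wM&=M\circ(w\,*_\bt)\,,&&w\in H,\label{M1}\\
M(\bt,Qe^w;z)&=e^{w/z}M(\bt+w,Q;z)\,,&&w\in H^2,\label{M2}\\
\rho^{-\dg}M(\bt,Q;z/\rho)\,\rho^{\dg}&=M(\rho^{1-\dg}\bt,Q\rho^{c_1};z)\,.\label{M3}
\end{align}
By the dimension axiom, each coefficient of $Q^\beta$ is a polynomial in the components of $\bt$ that lie in $H^{\ge4}$.

\section{Modular Gamma class}\label{sec:Z}

\subsection{Faddeev's function}
For $\tau\notin\R$, put
\[
\varphi(y,\tau)=\prod_{k\ge1}(1-e^yq^k)\ \text{ if }\Im\tau>0\,,\qquad
\varphi(y,\tau)=\prod_{k\ge0}(1-e^yq^{-k})^{-1}\ \text{ if }\Im\tau<0\,.
\]
In both cases $\varphi$ is $2\pi i$-periodic in $y$, and
\begin{equation}\label{phi}
\varphi(y+2\pi i\tau,\tau)=\varphi(y,\tau)/(1-e^yq)\,.
\end{equation}
Set $G_\gamma(y,\tau)=\varphi(y/j,\ttau)/\varphi(y,\tau)$ and $\C_\gamma=\{\tau\mid c\tau+d\notin\R_{\le0}\}$.

\begin{lem}\label{G}
The function $G_\gamma$ extends to a holomorphic function without zeros on a neighborhood of $\{0\}\times\C_\gamma$.
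\end{lem}

\begin{proof}
Off the real axis this is clear, since for $\Im\tau<0$ the two simple poles at $y=0$ cancel. For $\gamma=\sigma$, it is the standard property of Faddeev's function $\Phi_{\sf b}$, see \cite{Fa,GK}, because
\[
G_\sigma(y,\tau)=\Phi_{\sf b}\Bigl(\frac{y+\pi i(\tau-1)}{2\pi\sf b}\Bigr)^{-1},\qquad{\sf b}^2=\tau\,.
\]
In general, let $k=\lceil d/c\rceil$ and write $\gamma=\gamma'\left(\begin{smallmatrix}0&-1\\1&k\end{smallmatrix}\right)$. The bottom row of $\gamma'$ is $(kc-d,c)$, with $0\le kc-d<c$, and
\[
G_\gamma(y,\tau)=G_{\gamma'}\Bigl(\frac y{\tau+k},\frac{-1}{\tau+k}\Bigr)\,G_\sigma(y,\tau+k)\,.
\]
If $\tau$ is real and $c\tau+d>0$, then $\tau+k>0$, and the automorphy factor $(c\tau+d)/(\tau+k)$ of $\gamma'$ is positive. Now use induction on $c$. If $kc=d$, then $G_{\gamma'}=1$.
\end{proof}

\subsection{The cocycle}
Put
\[
\Gamma_\gamma(\tau)=G_\gamma(\,\cdot\,,\tau)\cl\,,\qquad
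B_\gamma(t,\tau)=\Gamma_\gamma(\tau)\,e^{\,ct/2\pi ij}\,j^{-\dg}.
\]
By Lemma \ref{G}, the operator $B_\gamma$ is holomorphic and invertible for $\tau\in\C_\gamma$. Write $S^{-1}=\sum_\beta Q^\beta T_\beta(q)$. The terms of the series \eqref{Z} are
\begin{equation}\label{term}
Z_{\beta,\beta'}(t,\tau)=e^{(t,\beta)+(t,\beta')/j}\;T_\beta(q)\,B_\gamma(t,\tau)\,S_{\beta'}(\tq)\,.
\end{equation}
They are meromorphic in $\tau\in\C_\gamma$, with poles only at rational points.

Formula \eqref{Z} makes sense off the real axis for any $\gamma\in SL_2(\Z)$. A direct computation gives the cocycle identity
\[
Z_{\gamma'\gamma}(t,\tau)=Z_\gamma(t,\tau)\,Z_{\gamma'}(t/j,\ttau)\,.
\]
By \eqref{diff}, the matrix $Z_\sigma$ solves a difference equation and its modular dual at once:
\begin{gather*}
Z_\sigma(t+2\pi i\tau\omega,\tau)=A(e^t,q)^{-1}Z_\sigma(t,\tau)\,,\\
Z_\sigma(t-2\pi i\omega,\tau)=Z_\sigma(t,\tau)\,A(e^{t/\tau},\tq)\,.
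\end{gather*}

\section{Solutions near roots of unity}\label{sec:roots}

\subsection{Adelic characterization}
We will use the following remark:
\begin{equation}\label{per}
\text{if $f\in s^{-1}\C[[y,s]]$ and $f(y+ms,s)=f(y,s)$, $m\ne0$, then $\partial_yf=0$.}
\end{equation}
Indeed, $e^{ms\partial_y}-1$ is the product of $ms\,\partial_y$ and an invertible operator.

Define $\delta_1$ by the conditions $\log\delta_1\in z^{-1}\C[[y,z]]$, $\log\delta_1(0,z)=0$, and
\begin{equation}\label{d1}
\log\delta_1(y+z,z)-\log\delta_1(y,z)=\log\frac{e^{y+z}-1}{y+z}\,,
\end{equation}
where the right-hand side has zero constant term. Up to a scalar, $\delta_1$ is the Euler--Maclaurin asymptotics of $\prod_{k\ge1}(y+kz)/(e^{y+kz}-1)$.

\begin{thm}[{\cite[Sections 5, 6]{GT}, \cite[Theorem 1]{Gi}}]\label{adelic}
{\rm(i)} There are a series $\bt(Q)\in H[[Q]]$ with $\bt(0)\in H^{\ge4}$ and an invertible matrix $R$ over $\C[[z]][[Q]]$ such that
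\[
S(Q,e^z)=\delta_1\cl\;M(\bt(Q),Q;z)\;R\,.
\]
{\rm(ii)} Let $\zeta$ be a root of unity of order $m>1$. There are an invertible series $\delta_\zeta\in\C[[y,s]]$, independent of $X$, and an invertible matrix $R'$ over $\C[[s]][[Q]]$ such that
\[
S(Q,\zeta e^s)=\delta_\zeta\cl\;m^{\dg}\,S(Q^m,e^{m^2s})\;R'.
\]
\end{thm}

We explain how to read this from the cited papers. They show that, expanded at $q=1$, the big $J$-function lies on the cone of fake quantum $K$-theory. That cone is $\delta_1\cl$ times the cone of quantum cohomology \cite{CG2}, and the tangent spaces of the latter are spanned by the columns of the matrices $M$ \cite[Appendix 2]{CG1}. Differentiating at the zero input gives (i). The class $\bt(0)$ is the residue of $\sum_i\log\delta_1(y_i,z)$ at $z=0$, so it lies in $H^{\ge4}$.

Expanded at $\zeta$, the big $J$-function lies in a linear space that does not depend on the input. This space is obtained from the tangent space in (i) by applying $\Psi^m$ and multiplying by $\delta_\zeta\cl$. Differentiating gives (ii). The matrices $R$ and $R'$ are invertible because they are invertible at $Q=0$.

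\subsection{Example $X=\CP^n$}
Closed formulae for $\delta_\zeta$ involve infinite products. Starting those products at $k=0$ instead of $k=1$ changes $\delta_\zeta$ by a factor that depends on $y$ but not on $s$. This factor matters for us. We therefore use only that $\delta_\zeta$ is independent of $X$, and determine it from projective spaces.

\begin{lem}\label{dz}
For $q=\zeta e^s$ we have $\delta_\zeta(y+ms,s)=h(y,s)\,\delta_\zeta(y,s)$, where
\[
h(y,s)=\frac{\prod_{k=1}^m(1-e^yq^k)}{1-e^{my}q^{m^2}}\,.
\]
\end{lem}

\begin{proof}
Note that $h\in\C[[y,s]]$ and $h(0,0)=1$. Let $X=\CP^n$, so that $H=\C[y]/y^{n+1}$ and $\delta_\zeta\cl=\delta_\zeta(y)^{n+1}/\delta_\zeta(0)$. Put
\[
I^{(k)}=P^kI(Qq^k,q;P)\,,\qquad k=0,\dots,n\,.
\]
By Theorem \ref{thmA}, these vectors span the same module over Laurent polynomials in $q$, completed in $Q$, as the columns of $S$. Hence, by Theorem \ref{adelic}\,(ii), the vector $\delta_\zeta^{-n-1}I$ is a combination, with coefficients $c_k\in\C[[s]][[Q]]$, of the vectors
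\[
m^{\dg}I^{(k)}(Q^m,q^{m^2})=e^{mky}+Q^m\frac{e^{mk(y+ms)}}{(1-e^{my}q^{m^2})^{n+1}}+O(Q^{2m})\,.
\]
Put $f(y)=\sum_kc_k|_{Q=0}\,e^{mky}$. Comparing the coefficients of $Q^0$ gives $f\equiv\delta_\zeta^{-n-1}$ modulo $y^{n+1}$. Comparing the coefficients of $Q^m$ shows that
\[
\frac{(\delta_\zeta(y)\,h)^{-n-1}-f(y+ms)}{(1-e^{my}q^{m^2})^{n+1}}
\]
lies in $H[[s]]$. The denominator is $(y+ms)^{n+1}$ times a unit. Therefore
\[
(\delta_\zeta(y)\,h)^{-n-1}\equiv\delta_\zeta(y+ms)^{-n-1}\pmod{(y,s)^{n+1}}\,.
\]
The series $\delta_\zeta(y+ms)/(\delta_\zeta(y)h)$ has constant term $1$, so it is congruent to $1$ modulo $(y,s)^{n+1}$. This holds for every $n$.
\end{proof}

Put $U_\zeta(y,s)=\delta_\zeta(y,s)\,\delta_1(my,m^2s)$ for $m>1$, and $U_1=\delta_1$. Theorem \ref{adelic}, Lemma \ref{dz} and formula \eqref{d1} give the following.

\begin{cor}\label{local}
For a root of unity $\zeta$ of order $m\ge1$ and $q=\zeta e^s$,
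\begin{equation}\label{loc}
S(Q,q)=U_\zeta\cl\;m^{\dg}\,M\bigl(\bt(Q^m),Q^m;m^2s\bigr)\,R_\zeta\,,
\end{equation}
where $R_\zeta$ is invertible over $\C[[s]][[Q]]$. Moreover,
\begin{equation}\label{U}
\frac{U_\zeta(y+ms,s)}{U_\zeta(y,s)}=-\,\frac{\prod_{k=1}^m(1-e^yq^k)}{m\,(y+ms)}\,.
\end{equation}
\end{cor}

\section{Cancellation of poles}\label{sec:poles}

\subsection{Expansion at a rational point}
Fix $r\in\Q$ with $j_0=cr+d>0$, and let $m$ be its denominator. The denominator of $\gamma r$ is $\tm=mj_0$. Put
\[
s=2\pi i(\tau-r)\,,\qquad\rho=j/j_0\,,\qquad\ts=s/(jj_0)\,,\qquad z=m^2s\,.
\]
Then $q=\zeta e^s$ and $\tq=\tz e^{\ts}$, where $\zeta$ and $\tz$ have orders $m$ and $\tm$. We have
\begin{equation}\label{rel}
\rho=1+\frac{cs}{2\pi ij_0}\,,\qquad\frac{\tm}j=\frac m\rho\,,\qquad
\tm\ts=\frac{ms}j\,,\qquad\tm^2\ts=\frac z\rho\,.
\end{equation}

Let $\Oc$ be the ring of formal sums $\sum_\nu e^{(t,\nu)}f_\nu$. Here $\nu$ runs over the classes $\beta+\beta'/j_0$, and each $f_\nu$ is a power series in $s$ whose coefficients are polynomials in $t$. Put $Q=e^t$ and $\tQ=e^{t/j}$. We regard $Q^\beta$ and
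\[
\tQ^\beta=e^{(t,\beta/j_0)}\exp\bigl((t,\beta)(1/j-1/j_0)\bigr)
\]
as elements of $\Oc$. Then $Z_\gamma$ is a matrix of formal sums of the same kind, except that the $f_\nu$ are Laurent series in $s$. Its $\nu$-th term is the Laurent expansion of the finite sum in Theorem \ref{th1}.

Call $\bt\in H\otimes\Oc$ \emph{admissible} if its term with $\nu=0$ has no component in $H^0$ and has its component in $H^2$ divisible by $s$. For such $\bt$, the matrix $M(\bt,Q^m;z)$ is well defined, by \eqref{M2} and the dimension axiom.

\begin{lem}\label{transport}
If $\bt_0,\bt_1$ are admissible and $\bt_0\equiv\bt_1$ modulo $s$, then the matrix $M(\bt_0,Q^m;z)^{-1}M(\bt_1,Q^m;z)$ is invertible over $\Oc$.
\end{lem}

\begin{proof}
Put $\bt_x=\bt_0+x(\bt_1-\bt_0)$ and $Y(x)=M(\bt_0,Q^m;z)^{-1}M(\bt_x,Q^m;z)$. By \eqref{M1},
\[
Y'(x)=-\,Y(x)\circ\Bigl(\frac{\bt_1-\bt_0}z\,*_{\bt_x}\Bigr),\qquad Y(0)=1\,.
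\]
The operator in parentheses has entries in $\Oc$, and its coefficients are polynomials in $x$. Its term with $\nu=0$ is the cup product with a class of positive degree. So for each $\nu$, only finitely many iterated integrals contribute to $Y(1)$, and $Y(1)$ has entries in $\Oc$. Exchanging $\bt_0$ and $\bt_1$ gives the inverse.
\end{proof}

\begin{lem}\label{class}
The series
\[
g(y)=U_\zeta(y,s)\;U_{\tz}(y/j,\ts)^{-1}\exp\Bigl(\frac{y\log\rho}{ms}\Bigr)
\]
equals $G_\gamma(y,\tau)$ up to an invertible factor from $\C[[s]]$.
\end{lem}

\begin{proof}
By \eqref{rel}, the shift of $y$ by $ms$ shifts $y/j$ by $\tm\ts$. By \eqref{U} and \eqref{rel},
\[
\frac{g(y+ms)}{g(y)}=\frac{\prod_{k=1}^m(1-e^yq^k)}{\prod_{k=1}^{\tm}(1-e^{y/j}\tq^{\,k})}\,.
\]
Here the two linear denominators from \eqref{U} contribute $1/\rho$, and the exponential contributes $\rho$.

Since $e^{ms}=q^m$ and $e^{\tm\ts}=\tq^{\,\tm}$, formula \eqref{phi} shows that $G_\gamma$ satisfies the same equation. By Lemma \ref{G}, $\log G_\gamma$ lies in $\C[[y,s]]$, while $\log g$ lies in $s^{-1}\C[[y,s]]$. The increments of both logarithms under the shift are power series with zero constant term, so they are equal. By \eqref{per}, the ratio $g/G_\gamma$ does not depend on $y$. Its value at $y=0$ is an invertible power series in $s$.
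\end{proof}

\begin{thm}\label{cancel}
The matrix $Z_\gamma$ has entries in $\Oc$ and is invertible over $\Oc$.
\end{thm}

\begin{proof}
Apply \eqref{loc} at $\tz$ and use \eqref{rel}:
\[
j^{-\dg}S(\tQ,\tq)=U_{\tz}(y/j,\ts)\cl\;m^{\dg}\rho^{-\dg}
M\bigl(\bt(\tQ^{\tm}),\tQ^{\tm};z/\rho\bigr)\,R_{\tz}\,.
\]
We have $\tQ^{\tm}\rho^{c_1}=Q^me^w$, where
\[
w=(1/\rho-1)\,mt+c_1\log\rho
\]
is divisible by $s$. By \eqref{M3} and \eqref{M2},
\[
\rho^{-\dg}M\bigl(\bt(\tQ^{\tm}),\tQ^{\tm};z/\rho\bigr)=e^{w/z}M(\bt_1,Q^m;z)\,\rho^{-\dg},
\qquad\bt_1=\rho^{1-\dg}\,\bt(\tQ^{\tm})+w\,.
\]
The classes $\bt_0=\bt(Q^m)$ and $\bt_1$ are admissible and congruent modulo $s$. So Lemma \ref{transport} lets us replace $\bt_1$ by $\bt_0$, at the cost of an invertible matrix over $\Oc$ on the right. Also $m^{\dg}e^{w/z}=e^{mw/z}m^{\dg}$, and
\[
\frac{mw}z=-\,\frac{ct}{2\pi ij}-\sum_i\frac{y_i\log\rho}{ms}\,.
\]
The first summand cancels the exponential factor in $B_\gamma$. By Lemma \ref{class}, the second summand combines with $\Gamma_\gamma$ and $U_{\tz}(y/j,\ts)\cl$ to give $U_\zeta\cl$, up to an invertible scalar. Hence
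\[
B_\gamma\,S(\tQ,\tq)=U_\zeta\cl\;m^{\dg}M(\bt_0,Q^m;z)\,R''
\]
with $R''$ invertible over $\Oc$. Comparing with \eqref{loc}, we obtain $Z_\gamma=R_\zeta^{-1}R''$.
\end{proof}

\subsection{Uniqueness of the class}

\begin{prop}\label{unique}
Let $g(y,\tau)$ be holomorphic and nonzero near $(0,r)$. Assume that for all projective spaces, the matrix \eqref{Z} with $\Gamma_\gamma$ replaced by $g\cl$ has entries in $\Oc$. Then $g/G_\gamma$ does not depend on $y$.
\end{prop}

\begin{proof}
Let $X=\CP^n$ and $f=(g/G_\gamma)^{n+1}$. Multiply the given matrix on the right by $Z_\gamma^{-1}$. By Theorem \ref{cancel}, the matrix $S^{-1}fS$ has no pole at $q=\zeta$. So $fI$ is a combination of the vectors $I^{(k)}$ with coefficients in $\C[[s]][[Q]]$.

The coefficients of $Q^l$ in $I$ are regular at $\zeta$ for $l<m$, and the coefficient of $Q^m$ is a unit divided by $(y+ms)^{n+1}$. Compare the coefficients of $Q^0$ and $Q^m$ as in Lemma \ref{dz}. This gives $f(y+ms)\equiv f(y)$ modulo $(y,s)^{n+1}$. As $n$ is arbitrary, $g/G_\gamma$ is invariant under the shift, and \eqref{per} applies.
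\end{proof}

\section{Analytic continuation}\label{sec:an}

In this section we assume that the difference equation converges.

\subsection{Estimates}
Put $D_N(q)=\prod_{k=1}^N\max(1,|1-q^k|^{-1})$.

\begin{lem}\label{bound}
The poles of $S_\beta$ and $T_\beta$ are roots of unity of order at most $|\beta|$. For $q$ in a compact subset of $\C^\times$,
\[
\|S_\beta(q)\|,\ \|T_\beta(q)\|\le C^{|\beta|}D_{|\beta|}(q)^{2n+1}.
\]
\end{lem}

\begin{proof}
Let $k=|\beta|$. Equation \eqref{diff} gives
\begin{equation}\label{rec}
q^kPS_\beta-S_\beta P=\sum S_{\beta'}A_{\beta''}\,,\qquad
T_\beta P-q^kPT_\beta=\sum q^{|\beta'|}A_{\beta''}T_{\beta'}\,,
\end{equation}
where the sums are over $\beta'+\beta''=\beta$ with $\beta''\ne0$. The operator $Y\mapsto q^kPY-YP$ equals $P\,(q^k-1-\mathcal N)$, where $\mathcal NY=P^{-1}YP-Y$ and $\mathcal N^{2n+1}=0$. This proves the claim about poles.

The norm of the inverse operator, multiplied by $\max(1,|q|^k)$, is at most $C\max(1,|1-q^k|^{-1})^{2n+1}$. Iterating \eqref{rec} expresses $S_\beta$ and $T_\beta$ as sums over ordered decompositions of $\beta$. There are at most $C^{|\beta|}$ decompositions, and in each of them a given value of $k$ occurs at most once.
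\end{proof}

\subsection{Continuation across the real axis}
Let $\Cc_\lambda$ be the set of $t\in H^2(X;\C)$ such that $\Re(t,\beta)<-\lambda|\beta|$ for all nonzero $\beta$ in the closed cone of curves.

\begin{thm}\label{analytic}
Let $\tau_0\in\R$ and $c\tau_0+d>0$. There are an open rectangle $\Omega\ni\tau_0$ and $\lambda>0$ with the following property. Let $V$ be the set of $t\in\Cc_\lambda$ such that $t/(c\tau+d)\in\Cc_\lambda$ for all $\tau\in\overline\Omega$. Then the series $\sum Z_{\beta,\beta'}$ converges on $V\times(\Omega\setminus\R)$, and its sum extends holomorphically to $V\times\Omega$.
\end{thm}

The set $V$ is open. For any bounded set of classes $t$, it contains $t-\lambda'\omega$ for all large $\lambda'$.

\begin{proof}
Choose a small rectangle $\Omega$, symmetric about the real axis, on whose closure $\Re j>0$. Choose it so that its vertical sides cross the real axis at quadratic irrationals. Then there is $0<\kappa<1/2$ such that $|k\tau-l|\ge\kappa/k$ for all $\tau\in\partial\Omega$ and all integers $k\ge1$, $l$.

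Consider a term \eqref{term} with $N=|\beta|+|\beta'|>0$. We have
\[
k\ttau-l=\bigl((ka-lc)\,\tau+(kb-ld)\bigr)/j\,.
\]
Choose an integer $C_0\ge1$ such that $|ka-lc|\le C_0N$ whenever $1\le k\le N$ and $|k\ttau-l|\le1$ for some $\tau\in\overline\Omega$. It can be taken independent of $N$. Put $N'=C_0N$ and
\[
E_N=\{\tau\in\overline\Omega\ \mid\ |k\tau-l|\ge\kappa/N'\ \text{ for all }1\le k\le N',\ l\in\Z\}\,.
\]
For $\tau\in E_N$, both $\tau$ and $\ttau$ satisfy the assumption of Lemma \ref{small}, with a constant independent of $N$. By Lemmas \ref{small} and \ref{bound}, there is $C_1$ such that
\begin{equation}\label{est}
\|Z_{\beta,\beta'}(t,\tau)\|\le C(t)\,(C_1e^{-\lambda})^N,\qquad\tau\in E_N\,,\ t\in V,
\end{equation}
with $C(t)$ locally bounded. Fix $\lambda$ so that $C_1e^{-\lambda}<1$.

The set $E_N$ contains $\partial\Omega$. It is obtained from $\overline\Omega$ by removing the discs $|\tau-l/k|<\kappa/(kN')$, where $l/k\in\Omega$ is a reduced fraction with $k\le N'$. There are $O(N^2)$ such discs. Their closures are disjoint because $\kappa<1/2$. Each pole of the term is the center of one of them. A given non-real $\tau\in\Omega$ belongs to $E_N$ for all large $N$, so the series converges there.

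By \eqref{est}, the function
\[
Z^*(t,\tau)=\frac1{2\pi i}\int_{\partial\Omega}\,\sum_{\beta,\beta'}Z_{\beta,\beta'}(t,\xi)\,\frac{d\xi}{\xi-\tau}
\]
is holomorphic on $V\times\Omega$. For non-real $\tau$, the residue theorem gives
\[
Z^*(t,\tau)=Z_\gamma(t,\tau)+\sum_{\beta,\beta'}\ \sum_{r\in\Omega\cap\Q}\Res_{\xi=r}\frac{Z_{\beta,\beta'}(t,\xi)}{\xi-\tau}\,.
\]
For large $N$, each residue is an integral over the boundary of the corresponding disc. This circle lies in $E_N$ and stays at distance at least $|\Im\tau|/2$ from $\tau$. By \eqref{est}, the double series converges absolutely.

We may therefore fix $r$ and group the terms by the value of $\beta+\beta'/(cr+d)$. By Theorem \ref{cancel}, each group has zero residue at $r$. Hence $Z^*=Z_\gamma$ off the real axis.
\end{proof}

\subsection{Flag varieties}

\begin{cor}\label{flag}
For $X=G/P$, the matrix $Z_\gamma$ extends to a meromorphic function on $H^2(X;\C)\times\C_\gamma$.
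\end{cor}

\begin{proof}
Let $\tau$ vary in a compact set off the real axis. By Lemma \ref{bound}, the series $S(e^t,q)^{\pm1}$ converge on some $\Cc_\lambda$. Finitely many shifts by $\pm2\pi i\tau\omega$ move any $t$ into $\Cc_\lambda$. Since $A$ is a polynomial in $Q$, equation \eqref{diff} continues $S^{\pm1}$ meromorphically to all $t$. Thus $Z_\gamma$ is meromorphic on $H^2(X;\C)\times(\C\setminus\R)$.

Take $\Omega$ and $V$ from Theorem \ref{analytic}, a ball $W_0\subset V$, and any larger concentric ball $W$. Then $Z_\gamma$ is meromorphic on the Hartogs domain
\[
(W_0\times\Omega)\cup(W\times(\Omega\setminus\R))\,.
\]
A subharmonic function bounded by a constant off the real axis is bounded by that constant everywhere. By Hartogs' lemma, the envelope of holomorphy of this domain is therefore $W\times\Omega$. By Levi's theorem, meromorphic functions extend to the envelope of holomorphy, see \cite{JP}.
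\end{proof}

\section{Limit $\tau\to0$}\label{sec:lim}

Let $\widehat\Gamma_X=\prod_i\Gamma(1-y_i)$ be the Gamma class. Put $\hb=-2\pi i\tau$, so that $q=e^{-\hb}$.

\begin{thm}\label{limit}
Let $X$ be a Fano variety with a convergent difference equation. Let $\tau\to0$ along a ray $0<\arg\tau<\pi/2$. Then for $E\in K(X)$, locally uniformly in $t\in H^2(X;\C)$,
\[
G_\sigma(0,\tau)^{-n}\,\hb^{\dg}\,Z_\sigma(t+c_1\log\hb,\tau)\,E\ \longrightarrow\
M(0,e^t;-1)^{-1}\,e^{-t}\,\widehat\Gamma_X\,(-2\pi i)^{\dg}\ch(E)\,.
\]
\end{thm}

By \eqref{M1} and \eqref{M2}, the right-hand side solves the quantum differential equations $\partial_wf+w*f=0$, $w\in H^2$. Up to normalization, it is the solution attached to the dual class $E^\vee$ in \cite{Ir,GGI}. For partial flag varieties, these are the hypergeometric solutions of \cite{TV}.

\begin{proof}
Put $\widehat S_\beta=\hb^{\dg+(c_1,\beta)}S_\beta(q)\,\hb^{-\dg}$, and define $\widehat A_\beta$ in the same way. Put $\widehat S=\sum_\beta e^{(t,\beta)}\widehat S_\beta$. The left-hand side is the product
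\[
\widehat S^{\,-1}\cdot\Bigl(\hb^{-c_1}\prod_i\frac{G_\sigma(\hb y_i,\tau)}{G_\sigma(0,\tau)}\Bigr)\,
e^{-t}\,(-2\pi i)^{\dg}\cdot S\bigl(e^{(t+c_1\log\hb)/\tau},\tq\bigr)E\,.
\]
We find the limits of the three factors.

On the given ray, $\tq\to0$ and $\Re(\log\hb/\tau)\to-\infty$ faster than $1/|\tau|$ grows. The functions $S_\beta$ are holomorphic in the unit disc, so Lemma \ref{bound} and the maximum principle give $\|S_\beta(\tq)\|\le C^{|\beta|}$ for $|\tq|\le1/2$. As $c_1$ is ample, the last factor tends to $E$.

Since $\tq\to0$, we have, in terms of the $q$-Gamma function,
\[
\frac{G_\sigma(\hb y,\tau)}{G_\sigma(0,\tau)}=(1+o(1))\prod_{k\ge1}\frac{1-q^k}{1-q^{k-y}}
=(1+o(1))\,\Gamma_q(1-y)\,(1-q)^{-y}.
\]
So the expression in parentheses tends to $\widehat\Gamma_X$.

By Lemma \ref{fano}, $\widehat S$ tends to $M(0,e^t;-1)$ term by term. It remains to bound the terms uniformly. By that lemma and \eqref{diff}, the matrices $\widehat A_\beta$ with $\beta\ne0$ are holomorphic at $\hb=0$ and vanish there. On a small circle $|\hb|=\eta$, their norms are at most $\eta^{(c_1,\beta)-n}C^{|\beta|}$. Given $R>0$, a suitable choice of $\eta$ and the Schwarz lemma give
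\[
\|\widehat A_\beta\|\le C_R\,|\hb|\,R^{-|\beta|}\,,\qquad|\hb|\le\eta\,.
\]
In the rescaled recursion \eqref{rec}, the nilpotent operator $\mathcal N$ is $O(\hb)$. On the ray we have $|1-q^k|\ge\varepsilon\min(k|\hb|,1)$ for some $\varepsilon>0$. Hence
\[
\|\widehat S_\beta\|\le C'_R\,\max\bigl(1/|\beta|,|\hb|\bigr)
\sum_{\beta'+\beta''=\beta,\ \beta''\ne0}\|\widehat S_{\beta'}\|\,R^{-|\beta''|}.
\]
By induction, $\|\widehat S_\beta\|\le C''_R\,(2/R)^{|\beta|}$ for all small $\hb$. Since $R$ is arbitrary, $\widehat S\to M(0,e^t;-1)$ locally uniformly in $t$. The limit is invertible, being a fundamental solution of \eqref{M1} up to the factor $e^t$.
\end{proof}

\appendix

\section{Small denominators}

\begin{lem}\label{small}
For each $\kappa>0$ there is $C$ with the following property. If $\tau\in\C$ and $|k\tau-l|\ge\kappa/N$ for all integers $1\le k\le N$ and $l$, then $D_N(e^{2\pi i\tau})\le C^N$.
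\end{lem}

\begin{proof}
Let $r_k$ be the distance from $k\tau$ to $\Z$. Then $|1-e^{2\pi ik\tau}|\ge\varepsilon\min(r_k,1/2)$ for an absolute constant $\varepsilon>0$. For $r<1/2$, let $n(r)$ be the number of $k\le N$ with $r_k\le r$. It is zero if $r<\kappa/N$.

The corresponding lattice points $(k,l)$ and the origin lie in the parallelogram $0\le k\le N$, $|k\Re\tau-l|\le r$, whose area is $2rN$. If they are not collinear, Pick's formula gives $n(r)\le4rN+1$. If they are collinear, they are multiples of one primitive vector, and $n(r)\le rN/\kappa$. In both cases $n(r)\le C'rN$, where $C'=4+1/\kappa$.

So the $p$-th smallest of the numbers $\min(r_k,1/2)$ is at least $p/(C'N)$. The lemma follows, since $N^N/N!\le e^N$.
\end{proof}

\section{Leading term at $q=1$}

\begin{lem}\label{fano}
Let $X$ be a Fano variety. Then $\hb^{\dg+(c_1,\beta)}S_\beta(e^{-\hb})\,\hb^{-\dg}$ is holomorphic at $\hb=0$, and its value there is the coefficient of $Q^\beta$ in $M(0,Q;-1)$.
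\end{lem}

\begin{proof}
Let $\beta\ne0$, $u\in H^{2k}$ and $v\in H^{2(n-l)}$. The virtual Kawasaki formula \cite{To} writes $\chi(X;(S_\beta u)\otimes v)$ as a sum over the components $\Sigma$ of the inertia stack of $\overline M_{0,2}(X,\beta)$:
\[
\sum_\Sigma\int_{[\Sigma]^{\rm vir}}\frac{\ev_1^*u\,\ev_2^*v\;c_\Sigma}{1-q\,\xi_\Sigma\,e^\psi}\,.
\]
Here $\xi_\Sigma$ is a root of unity and $c_\Sigma$ is a cohomology class independent of $q$. Put $p=\dim[\Sigma]^{\rm vir}-k-(n-l)$. The integral vanishes if $p<0$, and otherwise it has a pole of order at most $p+1$ at $\hb=0$.

For the identity component, $p+1=(c_1,\beta)+l-k$, and the leading term is $\langle u,v\psi^p\rangle_{0,2,\beta}\,\hb^{-p-1}$. The Todd class in the pairing $\chi$ only adds poles of lower order. So it suffices to show that every other component has virtual dimension less than $n-1+(c_1,\beta)$.

Let $g\ne1$ be an automorphism of a stable map $f\colon C\to X$. Let $\bar\beta$ be the degree of the induced map on $\bar C=C/\langle g\rangle$. By stability, $g$ acts nontrivially on the union of the non-contracted components, so $(c_1,\bar\beta)<(c_1,\beta)$.

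Call a node \emph{balanced} if its stabilizer acts trivially on the product of its two tangent lines. Let $n_1$ be the number of branch points of $\bar C$ that are smooth and unmarked. Let $n_2$ be the number of unbalanced nodes of $\bar C$. The invariant part of $\chi(C,f^*TX)$ has rank $n+(c_1,\bar\beta)$. The invariant deformations of the pointed curve have virtual dimension $-1+n_1-n_2$. It remains to see that $n_1\le n_2$.

Start at one of these $n_1$ branch points and move toward the first marked point. If we cross a balanced node, then the next component is rotated by its stabilizer, and we pass from one of its two fixed points to the other. We cannot reach the marked point through balanced nodes alone. Otherwise the only fixed points of $g$ would be the starting point, the nodes crossed and the first marked point, whereas $g$ also fixes the second marked point. So we arrive at an unbalanced node. That node determines the path, and hence $n_1\le n_2$.
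\end{proof}

\end{document}
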